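\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\DeclareMathOperator\E{E}
\let\P\relax
\DeclareMathOperator\P{P}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Yc}{\mathcal{Y}}
\def\e{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\done}{\hfill$\square$}
\allowdisplaybreaks

\begin{document}
\title{The Compound Channel with Noncausal State at the Encoder: A Factor-Two Gain and the Uncomputability of Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-component compound channel with discrete memoryless state known noncausally at the encoder is studied. Sharing one pair of auxiliary random variables among several channel uses is shown to improve on the Nair--El Gamal--Chia lower bound by a factor arbitrarily close to two, which is the largest factor possible. It is then shown that no computable bound is tight: no algorithm approximates the capacity within any fixed number of bits, even for deterministic channels. The same holds for the sum capacity of the two-receiver discrete memoryless broadcast channel without state. The proof is a reduction from the subgroup tests of Bowen, Chapman, Lubotzky, and Vidick.
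\end{abstract}

\section{Introduction}
Consider a sender who knows an i.i.d.\ state sequence in advance and must deliver a message over either of two state-dependent memoryless channels. Equivalently, a common message is to be sent over a discrete memoryless broadcast channel (DM-BC) $p(y_1,y_2|x,s)$ with state pmf $p(s)$. Let $C$ denote the capacity.

With one receiver the capacity is $\max\,(I(U;Y)-I(U;S))$, as shown by Gelfand and Pinsker~\cite{GP}. With two, Nair, El Gamal, and Chia~\cite[Theorem 1]{NEC} combined superposition and Marton coding to prove that
\begin{equation}\label{NEC}
C\ge \sup\min\Big\{I_1,\;I_2,\;\tfrac12\big(I_1+I_2-I(U;V|W,S)\big)\Big\},
\end{equation}
where $I_1=I(W,U;Y_1)-I(W,U;S)$, $I_2=I(W,V;Y_2)-I(W,V;S)$, and the supremum is over $p(w,u,v|s)$ and $x(w,u,v,s)$. Piantanida and Shamai~\cite{PS} gave a bound of the same type. To our knowledge, no better general bound is known. For two related problems, Marton's inner bound~\cite{HLL} and the Zhang--Berger region~\cite{ZB} were recently shown to be improved by their two-letter extensions. These results leave open how large such gains can be, and whether some other computable expression is tight.

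We answer both questions for the compound channel. Our achievable rates come from the following interleaved form of~\eqref{NEC}.

\begin{theorem}\label{thm:1}
Let $k\ge1$. Given $p(w,u,v|s^k)$ and $x^k(w,u,v,s^k)$, let $\bar Y_j$ be the entry of $Y_j^k$ at a uniformly random position, and let
\begin{align*}
I_1&=kH(\bar Y_1)-H(Y_1^k|W,U)-I(W,U;S^k),\\
I_2&=kH(\bar Y_2)-H(Y_2^k|W,V)-I(W,V;S^k).
\end{align*}
Then
\[
C\ge R^{(k)}:=\frac1k\sup\min\Big\{I_1,\;I_2,\;\tfrac12\big(I_1+I_2-I(U;V|W,S^k)\big)\Big\}.
\]
\end{theorem}

The bound~\eqref{NEC} is $R^{(1)}$, and product distributions show that $R^{(k)}\ge R^{(1)}$. Theorem~\ref{thm:1} follows easily from~\eqref{NEC}. Its interest lies in the size of the gain, which is unbounded already for $k=2$.

\begin{theorem}\label{thm:2}
For every $k\ge2$ and every sufficiently large integer $q$, there is a channel with
\[
R^{(1)}\le \frac q2+O(1),\qquad R^{(k)}\ge\Big(1-\frac1{2k}\Big)q-1 .
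\]
Every channel satisfies $C\le 2R^{(1)}$. Hence the supremum of $C/R^{(1)}$ is exactly $2$.
\end{theorem}

One would next like to replace~\eqref{NEC} by a computable formula for $C$. Our main result is that there is none.

\begin{theorem}\label{thm:3}
Given a Turing machine and a positive integer $\Delta$, one can compute an integer $r$ and a deterministic two-receiver DM-BC with uniformly distributed state such that $C\ge r$ if the machine halts and $C\le r-\Delta$ if it does not. Consequently, no algorithm approximates $C$ within any fixed additive constant.
\end{theorem}

In particular, every bound obtained by optimizing an information expression, with a computable number of letters and computable cardinalities, has an unbounded gap to capacity. The proof also covers broadcast channels without state.

\begin{corollary}\label{cor:1}
No algorithm approximates, within any fixed additive constant, the private-message sum capacity of two-receiver DM-BCs with rational transition probabilities.
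\end{corollary}

Uncomputability of capacity was known for channels with memory~\cite{EP}, and Agarwal~\cite{Ag} asked whether it occurs for memoryless networks. The undecidability results for network coding and entropy inequalities~\cite{Li,KY} concern exact solvability or validity rather than approximation.

The undecidable problem we start from is due to Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV,BCV}, whose work builds on $\mathrm{MIP}^*=\mathrm{RE}$~\cite{MIP}. Our channels adapt an idea from the Feige--Verbitsky counterexample on parallel repetition~\cite{FV}: an answer lists the questions of several rounds, so that one constraint drawn from a random graph serves all of these rounds. The main new step is a converse showing that every nearly optimal code must share constraints in this way.

Section~\ref{sec:2} proves Theorem~\ref{thm:1}, and Section~\ref{sec:3} gives the example for Theorem~\ref{thm:2}. Section~\ref{sec:4} proves Theorem~\ref{thm:3} and Corollary~\ref{cor:1}. Two lemmas are proved in the appendices.

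We use the notation of~\cite{EK}, with logarithms to base $2$. We write $\imath(X|Z)=-\log p(X|Z)$, $\imath(X;Y|Z)=\imath(X|Z)-\imath(X|Y,Z)$, and $x^+=\max\{x,0\}$.

\section{Achievability Scheme}\label{sec:2}
All alphabets are finite. A code of length $n$ and rate $R$ has an encoder $x^n(m,s^n)$ and decoders $\hat m_1(y_1^n)$, $\hat m_2(y_2^n)$. The message $M$ is uniform on $[1:2^{nR}]$ and independent of $S^n$. The capacity is the supremum of the rates at which both error probabilities can be made to vanish.

\subsection*{Interleaving}
Take $l$ independent copies of $(W,U,V,S^k,X^k,Y_1^k,Y_2^k)$. Shuffle their $n=lk$ positions by an independent uniform permutation $\Pi$. The shuffled state sequence is i.i.d.\ and independent of $\Pi$. Regard $n$ channel uses as one, and apply~\eqref{NEC} with $W'=(\Pi,W^l)$, $U'=U^l$, and $V'=V^l$.

\subsection*{Analysis of the rate}
The quantities $H(Y_1^n|W',U')$, $I(W',U';S^n)$, their analogues for receiver 2, and $I(U';V'|W',S^n)$ are each $l$ times their values for one copy. Given its type, $Y_j^n$ is uniform on the type class, and the type converges in probability to the pmf of $\bar Y_j$. Hence $H(Y_j^n)\ge nH(\bar Y_j)-o(n)$. Dividing by $n$ and letting $l\to\infty$ proves Theorem~\ref{thm:1}.\done

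\medskip\noindent{\em Remarks}:
\begin{enumerate}
\item Taking $W$ to be the message of a good code and using Fano's inequality gives $C=\sup_kR^{(k)}$.
\item Let $C_1,C_2$ be the two Gelfand--Pinsker capacities. In~\eqref{NEC}, let $W$ be a fair coin, independent of $S$, that selects a receiver. Use the optimal auxiliary and input for that receiver, and make the other auxiliary constant. This gives $R^{(1)}\ge\frac12\min\{C_1,C_2\}\ge C/2$, the general inequality in Theorem~\ref{thm:2}.
\end{enumerate}

\section{Example}\label{sec:3}
We first introduce two tools. A \emph{word} is an $m$-bit string whose last $a$ bits are called its \emph{tag}. Given $F:\{0,1\}^{m-a}\times\{0,1\}^{m-a}\to\{0,1\}^a$, a pair of words $A=(\alpha,z)$, $B=(\beta,z')$ is \emph{valid} if $z\oplus z'=F(\alpha,\beta)$. A random word $A$ is \emph{light} on the event $\{\imath(A)>\theta\}$. For random words $A_1,A_2,B_1,B_2$, define
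\begin{align*}
\Ec_1&=\{(A_1,B_1)\text{ is valid, and }A_1,B_1\text{ are light}\},\\
\Ec_2&=\Ec_1\cap\{(A_2,B_2)\text{ is valid, }A_2,B_2\text{ are light, and }\alpha_1\ne\alpha_2\}.
\end{align*}
The following lemma is a form of the known fact that a random function is a non-malleable two-source extractor~\cite{CG}. We prove it in Appendix~\ref{app:1}.

\begin{lemma}\label{lem:F}
Given positive integers $a<m$ and $\theta\ge7a+2\log m+10$, one can compute an $F$ with the following properties. If $(A_1,A_2)$ is independent of $(B_1,B_2)$, then $\P(\Ec_t)\le3\cdot2^{-ta}$ for $t=1,2$. For an arbitrary joint distribution,
\begin{equation}\label{eq:F}
I(A_1,A_2;B_1,B_2)\ge a\big(\P(\Ec_1)+\P(\Ec_2)\big)-3 .
\end{equation}
In particular, taking the two pairs equal, $I(A_1;B_1)\ge a\P(\Ec_1)-3$.
\end{lemma}

Next, let $h$ be a uniformly random function into $\{0,1\}^\rho$, independent of $(A,Z)$. Given $(A,Z)$, the mean of $p(h(A)|h,Z)$ is at most $p(A|Z)+2^{-\rho}$. Jensen's inequality therefore gives
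\begin{equation}\label{eq:hash}
H(h(A)|h,Z)\ge\E\min\{\rho,\imath(A|Z)\}-1 .
\end{equation}

We now define the channel. Fix $k\ge2$ and set $a=q$, $\theta=q^2$, $b=q^3$, $m=kb+a$, and $\rho=a+b$. The state is a pair $(S_1,S_2)$ of independent uniform $b$-bit strings. The input is $(j,\alpha,\beta,z)$, where $j\in[1:k]$, each of $\alpha,\beta$ consists of $k$ blocks of $b$ bits, and $z\in\{0,1\}^a$. The channel overwrites block $j$ of $\alpha$ by $S_1$ and block $j$ of $\beta$ by $S_2$. It then forms
\[
A=(\alpha,z),\qquad B=(\beta,z\oplus F(\alpha,\beta)),\qquad \hat A=(j,A),\qquad\hat B=(j,B),
\]
and outputs $Y_1=(h_1,h_1(\hat A))$ and $Y_2=(h_2,h_2(\hat B))$. The functions $h_1,h_2$ into $\{0,1\}^\rho$ are uniformly random channel noise, unknown to the encoder.

\subsection{Lower bound on $R^{(k)}$}
Let $\alpha=S_1^k$ and $\beta=S_2^k$, let $z$ be uniform and independent of $S^k$, and send $(j,\alpha,\beta,z)$ at position $j$. The words $A,B$ are then the same at all $k$ positions. Take $W=\emptyset$, $U=A$, and $V=B$. We have $I(U;S^k)=I(V;S^k)=kb$ and $I(U;V|S^k)=a$. Also $H(Y_1^k|U)=kH(h_1)$, while $H(\bar Y_1)\ge H(h_1)+\rho-1$ by~\eqref{eq:hash}; likewise for receiver 2. Thus $I_1,I_2\ge k(a-1)$, and $R^{(k)}\ge a-1-a/(2k)$.

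\subsection{Upper bound on $R^{(1)}$}
Fix any choice in~\eqref{NEC}, and put
\begin{gather*}
\xi_1=\imath(\hat A|W,U),\qquad\xi_2=\imath(\hat B|W,V),\\
\iota_1=\imath(W,U;S),\qquad\iota_2=\imath(W,V;S),\qquad\iota_3=\imath(U;V|W,S).
\end{gather*}
By~\eqref{eq:hash}, $I(W,U;Y_1)\le\E(\rho-\xi_1)^++1$, and similarly for receiver 2. So twice the third term of~\eqref{NEC} is at most $2+\E\Phi$, where
\[
\Phi=(\rho-\xi_1)^++(\rho-\xi_2)^+-\iota_1-\iota_2-\iota_3 .
\]
Write $\zeta\succeq t$ on an event $\Ec$ if $\E[1_\Ec(t-\zeta)^+]=O(1)$. This holds whenever $\E[1_\Ec2^{-\zeta}]=O(2^{-t})$. In particular, every information density is $\succeq0$. Since $\hat A$ determines $S_1$,
\[
\E2^{-\xi_1-\iota_1}\le\sum_{w,u,\hat a}p(w,u,\hat a)\sum_sp(s)p(\hat a|w,u,s)\le2^{-b}.
\]
Hence $\xi_1+\iota_1\succeq b$, and similarly $\xi_2+\iota_2\succeq b$.

Given $(W,U,V)$, the variables $S$ and $(\hat A,\hat B)$ determine each other. Expanding the logarithms therefore gives
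\begin{equation}\label{eq:id}
\xi_1+\xi_2+\iota_1+\iota_2+\iota_3=2b+\imath(W;S)+\imath(U,\hat A;V,\hat B|W).
\end{equation}
Let $\Ec$ be the event that $\imath(A|W)>\theta$ and $\imath(B|W)>\theta$. Applying Lemma~\ref{lem:F} to the product of the marginals given $W$, we get
\[
\E\big[1_\Ec2^{-\imath(U,\hat A;V,\hat B|W)}\big]\le3\cdot2^{-a}.
\]
On $\Ec^c$, either $S_1$ or $S_2$ lies in a set of size at most $k2^\theta$ determined by $W$. Thus $\E[1_{\Ec^c}2^{-\imath(W;S)}]\le2k2^{\theta-b}\le2^{-a}$ for large $q$. It follows that~\eqref{eq:id} is $\succeq2b+a$.

Now $\Phi$ is the maximum of the four expressions obtained by replacing each $(\rho-\xi_j)^+$ by $0$ or by $\rho-\xi_j$. By the bounds above, each such expression $\Phi'$ satisfies $\E(\Phi'-a)^+=O(1)$. Hence $\E\Phi\le a+O(1)$ and $R^{(1)}\le a/2+O(1)$. This completes the proof of Theorem~\ref{thm:2}.\done

\section{Classes of Channels with Uncomputable Capacity}\label{sec:4}
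For $k=2$, the scheme above halves the cost of the tags by pairing the positions. The next lemma, proved in Appendix~\ref{app:2}, says that this is essentially the only way to halve it, at any block length.

\begin{lemma}\label{lem:rigid}
Let $a,m,\theta,F$ be as in Lemma~\ref{lem:F}, let $b$ be a positive integer, and let
\[
\e\ge\max\{1/a,\;a/\theta,\;\theta/b,\;m/b-2\}.
\]
Let $Z$ and valid pairs $(A_i,B_i)$, $i\in[1:N]$, have an arbitrary joint distribution. Let $P_i$ be a $b$-bit function of $A_i$ and $Q_i$ a $b$-bit function of $B_i$, and suppose that $H(P^N|Z)$ and $H(Q^N|Z)$ are at least $(1-\e)bN$. Then, with absolute implied constants:
\begin{enumerate}
\item[(a)] $I(A^N;B^N|Z)\ge(\frac12-O(\e))aN$.
\item[(b)] If $I(A^N;B^N|Z)\le(\frac12+\e)aN$, there is a matching on $[1:N]$, generated from $(B^N,Z)$ and independent randomness, in which the expected number of pairs $\{i,j\}$ with $\alpha_i=\alpha_j$ is at least $(\frac12-O(\e^{1/14}))N$.
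\end{enumerate}
\end{lemma}

We use several such matchings to make a good code define a group action on its positions. A \emph{test} consists of a finite subset $K$ of the free group on $d$ generators and a family $\Pc$ of subsets of $K$. In an action of the free group on a nonempty finite set, a point $i$ \emph{passes} if $\{w\in K:wi=i\}\in\Pc$.

\begin{theorem}[{\cite[Section 7]{BCLV}, with \cite[Theorem 1.1]{BCV}}]\label{thm:AL}
Given a Turing machine, one can compute a test and a rational $\lambda>0$ with the following properties. If the machine halts, there is a finite action in which every point passes. If it does not halt, at least a fraction $\lambda$ of the points fail in every finite action.
\end{theorem}

In~\cite{BCLV} a test is a distribution over finitely many conditions of this kind; we have taken the conjunction of those with positive probability.

We make two normalizations. First, in the halting case we may assume that no generator has a fixed point. To arrange this, add a generator $g_0$ and substitute $gg_0$ for each old generator $g$ in $K$. Every new action induces an old one with the same failing points. An old action lifts to two copies of its set, with $g_0$ only exchanging the copies and each other generator acting as before and also exchanging them. Second, we enlarge $K$ to a ball around the identity $e$, letting $\Pc$ ignore the added elements.

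\subsection{A class of deterministic channels with state}
Index the generators by $g\in[1:d]$. For a large integer $q$, set
\[
a=q,\qquad\theta=\ell=q^2,\qquad b_g=q^{g+2},\qquad\chi=|K|^2,\qquad K_g=\{w\in K:wg\in K\}.
\]
In this section, implied constants depend only on the test and can be computed from it. Each channel use has an \emph{out-port} and an \emph{in-port} for each $g$.

\begin{itemize}
\item The state $(S_1,S_2)$ consists of independent uniform bits. Each $S_j$ contains a $b_g$-bit string $\mathrm{key}_j$ for each port of each $g$. In addition, $S_1$ contains a \emph{name} $\nu\in\{0,1\}^\ell$.
\item The input contains a coloring $c:K\to[1:\chi]$ with $\{w:c(w)=c(e)\}\in\Pc$, and a table $\tau:[1:\chi]\to\{0,1\}^\ell$ with $\tau(c(e))=0$. For each port it contains two $b_g$-bit strings $\mathrm{guess}_1,\mathrm{guess}_2$ and a tag $z\in\{0,1\}^a$. Finally, it contains a pad of $(\chi-1)\ell+da$ bits.
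\end{itemize}
We may assume that an admissible coloring exists, since otherwise the machine does not halt. Define labels $\Lambda(w)=(c(w),\nu\oplus\tau(c(w)))$. Then $\Lambda(e)$ contains $\nu$, and
\begin{equation}\label{eq:pass}
\{w\in K:\Lambda(w)=\Lambda(e)\}\in\Pc .
\end{equation}
At the ports of $g$, the channel forms the strings
\[
\begin{array}{lll}
\text{out-port:}&\alpha=\big(\mathrm{key}_1,\mathrm{guess}_1,(\Lambda(wg))_{w\in K_g}\big),&\beta=(\mathrm{key}_2,\mathrm{guess}_2,0\cdots0),\\[2pt]
\text{in-port:}&\alpha=\big(\mathrm{guess}_1,\mathrm{key}_1,(\Lambda(w))_{w\in K_g}\big),&\beta=(\mathrm{guess}_2,\mathrm{key}_2,0\cdots0),
\end{array}
\]
and the words $A=(\alpha,z)$ and $B=(\beta,z\oplus F_g(\alpha,\beta))$. These words have a common length $m_g=2b_g+O(q^2)$, and $F_g$ is given by Lemma~\ref{lem:F}. The outputs are
\[
Y_1=(S_1,c,\tau,\text{all the words }A),\qquad Y_2=(S_2,\text{the pad},\text{all the words }B).
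\]
Let $r=(\chi-1)\ell+2\sum_g(b_g+a)$. Counting the values that can occur,
\begin{equation}\label{eq:size}
\log|\Yc_1|\le\log|\Sc_1|+r+O(1),\qquad\log|\Yc_2|\le\log|\Sc_2|+r+da .
\end{equation}

\subsection{Achievability when the machine halts}\label{sec:halt}
Take an action on $[1:k]$ in which every point passes and no generator has a fixed point. Color $[1:k]$ with $\chi$ colors so that, for each $i$, distinct points of $\{wi:w\in K\}$ have distinct colors. This is possible because each point conflicts with fewer than $|K|^2$ others.

At position $i$, let $c(w)$ be the color of $wi$, and let $\tau(c(w))=\nu_i\oplus\nu_{wi}$. Thus $\Lambda_i(w)$ consists of the color and the name of $wi$. Pair the out-port of $g$ at $i$ with the in-port of $g$ at $gi$, and let the guesses of each port be the keys of its partner. Paired ports then have the same $\alpha$ and the same $\beta$. The tags $z$, the pads, and the unused table entries are independent and uniform; together they form $W$.

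Now $Y_1^k$ is a function of $(W,S_1^k)$. Also, $Y_2^k$ is a function of $(W,S_2^k)$ and the $kd$ values $F_g(\alpha,\beta)$, one for each pair of ports. Therefore
\[
H(Y_1^k|W)\le k\log|\Sc_1|,\qquad H(Y_2^k|W)\le k(\log|\Sc_2|+da).
\]
At any single position, the state, guesses, tags, pad, and $\chi-1$ free table entries are independent and uniform. Here we use $gi\ne i$. Hence $H(\bar Y_1)\ge\log|\Sc_1|+r$ and $H(\bar Y_2)\ge\log|\Sc_2|+r+da$. Theorem~\ref{thm:1} with $U=V=\emptyset$ gives $C\ge r$.

\subsection{Converse when the machine does not halt}
The next lemma allows nonuniform states, as needed for Corollary~\ref{cor:1}.

\begin{lemma}\label{lem:sound}
There is a $q_0$, computable from the test and $\lambda$, such that the following holds. If the machine does not halt and $q\ge q_0$, then for every $n$ and every joint distribution of $(S^n,X^n)$,
\begin{equation}\label{eq:sound}
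I(Y_1^n;Y_2^n)+\sum_{j=1}^2\big(n\log|\Sc_j|-H(S_j^n)\big)>n(da+3\sqrt q).
\end{equation}
\end{lemma}

\begin{IEEEproof}
Suppose that~\eqref{eq:sound} fails. We construct an action on $[1:n]$ in which almost every point passes. Put $\eta=q^{-1/28}$.

\emph{Matchings.} Let $A^{(g)},B^{(g)}$ be the words at the $N=2n$ ports of $g$, and let $Z_g=(B^{(1)},\dots,B^{(g-1)})$. By the chain rule,
\[
\sum_{g=1}^dI(A^{(g)};B^{(g)}|Z_g)\le I(Y_1^n;Y_2^n)\le n(da+3\sqrt q).
\]
Each $S_j^n$ has entropy within $O(nq)$ of the maximum, and $Z_g$ has $O(nb_g/q)$ bits. So Lemma~\ref{lem:rigid} applies with the keys as $P_i,Q_i$ and with $\e=O(1/q)$. By part (a), each term of the sum is at least $(1-O(1/q))an$. Each term is therefore at most $(1+O(q^{-1/2}))an$. Part (b), with $\e=O(q^{-1/2})$, gives a matching $\Mc_g$ of the ports of $g$ in which, on average, at least $(1-O(\eta))n$ pairs have equal $\alpha$.

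The collection $\Mc=(\Mc_1,\dots,\Mc_d)$ is generated from $Y_2^n$ and independent randomness. Hence $I(S_1^n;\Mc)\le I(Y_1^n;Y_2^n)$, and
\begin{equation}\label{eq:def}
H(S_1^n|\Mc)\ge n\log|\Sc_1|-O(nq).
\end{equation}

\emph{Coincidences are rare.} Let $\zeta_1,\dots,\zeta_L$ be either the $n$ names or the $2n$ strings $\mathrm{key}_1$ of one generator, and let $\ell'\ge q^2$ be their length. Let $\phi:[1:L]\to[1:L]$ be determined by $\Mc$, and put
\[
J=\{i:\phi(i)\ne i,\ \zeta_{\phi(i)}=\zeta_i\}.
\]
The graph on $[1:L]$ with edges $\{i,\phi(i)\}$, $i\in J$, has at most $L-|J|/2$ components, and $\zeta$ is constant on each. Thus $H(\zeta^L|\Mc)\le L+\ell'(L-\E|J|/2)$. Comparing with~\eqref{eq:def} gives
\begin{equation}\label{eq:coll}
\E|J|=O(n/q).
\end{equation}

\emph{The action.} Two out-ports, or two in-ports, with equal $\alpha$ have equal $\mathrm{key}_1$. By~\eqref{eq:coll}, $\Mc_g$ contains on average $O(n/q)$ such pairs. Define $gi=j$ whenever $\Mc_g$ matches the out-port at $i$ to the in-port at $j$, and extend this partial injection to a permutation by a fixed rule. We obtain an action on $[1:n]$ determined by $\Mc$. Call the $g$-edge from $i$ to $gi$ \emph{good} if its two ports have equal $\alpha$. The expected number of bad edges is $O(\eta n)$.

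On a good edge, $\Lambda_i(wg)=\Lambda_{gi}(w)$ whenever $w,wg\in K$. Read backwards, this says that $\Lambda_{gi}(w'g^{-1})=\Lambda_i(w')$ whenever $w',w'g^{-1}\in K$. Suppose that the paths from $i$ along all reduced words in $K$ use only good edges. Since $K$ is a ball, following these paths gives
\[
\Lambda_i(w)=\Lambda_{wi}(e)\qquad\text{for all }w\in K.
\]
Each bad edge affects $O(1)$ points $i$, so on average this holds for all but $O(\eta n)$ points.

For such a point, $wi=i$ implies $\Lambda_i(w)=\Lambda_i(e)$. Conversely, $\Lambda_i(w)=\Lambda_i(e)$ implies $\nu_{wi}=\nu_i$. By~\eqref{eq:coll} with $\phi(i)=wi$, this forces $wi=i$ outside a set of expected size $O(n/q)$. By~\eqref{eq:pass}, all remaining points pass. Some realization of $\Mc$ therefore gives an action in which only a fraction $O(q^{-1/28})$ of the points fail. This is less than $\lambda$ once $q$ exceeds a computable threshold, contradicting Theorem~\ref{thm:AL}.
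\end{IEEEproof}

Suppose now that a rate $R>r-\sqrt q$ is achievable. The outputs determine the state, so $H(Y_1^n,Y_2^n|M)\ge n\log(|\Sc_1||\Sc_2|)$. Fano's inequality and~\eqref{eq:size} give
\[
2nR\le I(M;Y_1^n)+I(M;Y_2^n)+o(n)\le n(2r+da+O(1))-I(Y_1^n;Y_2^n|M)+o(n).
\]
Hence, for $q$ above a computable threshold and $n$ large, $I(Y_1^n;Y_2^n|M)\le n(da+3\sqrt q)$. The same bound holds conditioned on some value of $M$, and the state is uniform under this conditioning. This contradicts Lemma~\ref{lem:sound}. So $C\le r-\sqrt q$, and taking also $q\ge\Delta^2$ proves Theorem~\ref{thm:3}.\done

\subsection{A class of broadcast channels without state}
Let $\rho$ be an integer with $2^\rho\ge\max_j|\Yc_j|$. Define a DM-BC whose input is $(S_1,S_2,X,T_1,T_2)$, with $T_j\in\{0,1\}^\rho$. It computes $Y_1,Y_2$ as above and outputs
\[
\tilde Y_j=\big(S_j,\,h_j,\,h_j(Y_j,T_j)\big),
\]
where $h_j$ is a uniformly random function into $\{0,1\}^\rho$. Put $r'=\log(|\Sc_1||\Sc_2|)+2\rho-da$.

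Suppose that the machine halts. Use the distribution of Section~\ref{sec:halt} with $W$ fixed and with independent uniform $T_1^k,T_2^k$. For $U_j=(Y_j^k,T_j^k)$ we have $I(U_1;U_2)\le kda$. By~\eqref{eq:hash}, $I(U_j;\tilde Y_j^k)\ge k(\log|\Sc_j|+\rho-1)$. Marton's bound~\cite{Ma} achieves the sum rate $I(U_1;\tilde Y_1^k)+I(U_2;\tilde Y_2^k)-I(U_1;U_2)$ per $k$ uses. So the sum capacity is at least $r'-2$.

Suppose that the machine does not halt. For any $Z'$, Jensen's inequality gives
\[
\E(\imath(Y_j|Z')-\rho)^+\le\log(1+|\Yc_j|2^{-\rho})\le1.
\]
Together with~\eqref{eq:hash}, this yields $H(\tilde Y_j|Z)\ge H(h_j)+H(Y_j|Z)-2$ whenever $h_j$ is independent of the pair consisting of $Z$ and the input. Let $M_1,M_2$ be the private messages of a good code with rates $R_1,R_2$. Apply the last inequality at position $i$ with $Z=(M_j,Y_j^{i-1},\tilde Y_{j,i+1}^n)$. The resulting differences telescope to
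\[
H(\tilde Y_j^n|M_j)\ge nH(h_j)+H(Y_j^n|M_j)-2n .
\]
Also $H(\tilde Y_j^n)\le H(S_j^n)+nH(h_j)+n\rho$. Since the messages are independent, $H(Y_1^n|M_1)+H(Y_2^n|M_2)\ge I(Y_1^n;Y_2^n)$. Fano's inequality and Lemma~\ref{lem:sound} now give
\[
n(R_1+R_2)\le H(S_1^n)+H(S_2^n)-I(Y_1^n;Y_2^n)+n(2\rho+4)+o(n)\le n(r'+4-3\sqrt q)+o(n).
\]
The two cases differ by at least $3\sqrt q-6$, which proves Corollary~\ref{cor:1}.\done

\section{Conclusion}
The bound~\eqref{NEC} can lose a factor arbitrarily close to two, and never more. No computable replacement comes within a bounded number of bits of capacity, even for two deterministic components. Our channels have very large alphabets, so the results do not exclude formulas for small alphabets. We also leave open whether an algorithm can approximate $C$ within a multiplicative factor smaller than two.

\appendices
\section{Proof of Lemma~\ref{lem:F}}\label{app:1}
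Let $L=16m4^a$ and $t\in\{1,2\}$. A \emph{configuration} is a pair of lists, each of at most $L$ $t$-tuples of words, with two properties: all $\alpha$-parts in the first list are distinct, and in each of the $t$ coordinates the $\beta$-parts in the second list are distinct. Its \emph{score} is the number of pairs of tuples, one from each list, that are valid in all $t$ coordinates.

Choose $F$ uniformly at random. The arguments of $F$ that enter a given score are all distinct. The score is therefore binomial with mean at most $L^22^{-ta}$. By the Chernoff bound, it exceeds $2L^22^{-ta}$ with probability at most $\exp(-16mL/3)$. There are at most $2\cdot2^{6mL}$ configurations. Hence some $F$ makes every score at most $2L^22^{-ta}$, and such an $F$ can be found by exhaustive search.

Suppose that $(A_1,A_2)$ is independent of $(B_1,B_2)$. Independently draw $L$ copies of $(A_1,\dots,A_t)$ and $L$ copies of $(B_1,\dots,B_t)$. Discard every tuple containing a word that is not light. If $t=2$, also discard the $A$-tuples with $\alpha_1=\alpha_2$. The remaining lists have expected score $L^2\P(\Ec_t)$.

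A sampled word is light and has a prescribed first part with probability at most $2^{a-\theta}$. So the lists fail to be a configuration with probability at most $4L^22^{a-\theta}\le2^{-2a}$. Hence $\P(\Ec_t)\le2\cdot2^{-ta}+2^{-2a}\le3\cdot2^{-ta}$.

For a general joint distribution, apply the inequality $D(P\|Q)\ge\E_P\varphi-\log\E_Q2^\varphi$. Take $Q$ to be the product of the laws of $(A_1,A_2)$ and $(B_1,B_2)$, and take $\varphi=a(1_{\Ec_1}+1_{\Ec_2})$. Since $\E_Q2^\varphi\le1+3+3$, we obtain~\eqref{eq:F}.\done

\section{Proof of Lemma~\ref{lem:rigid}}\label{app:2}
We reveal words in random order and record when other words become predictable. Near equality in (a) will force a typical word to become predictable through one particular partner.

We may assume that $\e$ is below a small absolute constant and that $I(A^N;B^N|Z)\le aN$. All information quantities and densities below are conditioned on $Z$, which we suppress. The random index sets $T,T'$ are independent of all the data, and are also conditioned upon. A random set of \emph{density} $t$ contains each index independently with probability $t$. A \emph{disjoint pair of density $t$} independently assigns each index to $T$, to $T'$, or to neither, with probabilities $t,t,1-2t$. In probabilities and expectations, a free index $i$ is uniform on $[1:N]$.

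Let $\Theta$ be independent and uniform on $[\theta+1:2\theta]$. Say that $X$ is \emph{known from} $Y$ on the event $\{\imath(X|Y)\le\Theta\}$. The negative part of an information density has mean at most $1$. Hence
\begin{align}
\P\{X\text{ is known from }Y\text{ but not from }(Y,Y')\}&\le2/\theta,\label{K1}\\
\P\{X\text{ is known from }(Y,Y')\text{ but not from }Y\}&\le(I(X;Y'|Y)+2)/\theta.\label{K2}
\end{align}
A known value lies in a list of size at most $2^{2\theta}$ determined by $Y$. So for any $l$-bit function $\varphi$,
\begin{equation}\label{K3}
H(\varphi(X)|Y)\le1+2\theta+l\,\P\{X\text{ is not known from }Y\}.
\end{equation}
Inequality~\eqref{K3} also holds with the fixed threshold $\theta$ in place of $\Theta$.

Define
\[
f_i(T)=1\{B_i\text{ is known from }B_{T\setminus i}\},\qquad g_i(T)=1\{A_i\text{ is known from }A_{T\setminus i}\}.
\]
For $T$ of density $t$, let
\[
\psi_B(t)=\E f_i(T),\qquad\Psi_B(t)=\int_0^t\psi_B(s)\,ds,\qquad G_B(t)=\frac{H(B_T)}{bN}.
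\]
Define $\psi_A,\Psi_A,G_A$ in the same way. We omit the subscript in statements that hold for both. For a disjoint pair of density $t$, let $\omega(t)=\E f_i(T)g_i(T')$. By~\eqref{K1}, $\psi$ and $\omega$ are nondecreasing up to an additive $O(\e)$.

\subsection{Counting known words}
Let $D(T)=T\cup\{i:f_i(T)=1\}$. For any random set $J\subseteq D(T)$,
\begin{equation}\label{eq:J}
H(J,Q_J)\ge b\E|J|-\e bN,\qquad H(J,Q_J|B_T)\le(1+2\theta)N=O(\e bN).
\end{equation}
The first bound follows from $H(Q^N)\le H(J,Q_J)+b(N-\E|J|)$. The second follows by describing $J$ and, for each $i\in J$, a position in a list. Taking $J=D(T)$ gives the left inequality in
\begin{equation}\label{eq:G}
t+(1-t)\psi(t)-O(\e)\le G(t)\le2t-2\Psi(t)+O(\e).
\end{equation}
The right inequality follows from~\eqref{K3} and the identity $\frac d{dt}H(B_T)=\sum_iH(B_i|B_{T\setminus i})$.

Put $\Gamma(t)=(t^2/2-\Psi(t))/(1-t)^2$. Then $\Gamma(0)=0$, and~\eqref{eq:G} gives
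\begin{equation}\label{eq:Gamma}
\frac{d\Gamma}{dt}=\frac{t-(1-t)\psi(t)-2\Psi(t)}{(1-t)^3}\ge-O(\e),\qquad0\le t\le\tfrac12 .
\end{equation}

\subsection{Revealing words on both sides}
Give each index an independent uniform time in $[0,\frac12]$, at which it joins $T$ or $T'$ according to a fair coin. At time $t$, $(T,T')$ is a disjoint pair of density $t$. When $i$ joins either set, the nonnegative quantity $I(A^N;B^N|B_T,A_{T'})$ decreases by at least $I(A_i;B_i|B_T,A_{T'})$, evaluated just before the step. Hence
\[
I(A^N;B^N)\ge2\int_0^{1/2}\sum_iI(A_i;B_i|B_{T\setminus i},A_{T'\setminus i})\,dt .
\]
By Lemma~\ref{lem:F}, each summand is at least $a$ times the probability that neither word is known from the conditioning, minus $3$. By~\eqref{K2}, for each fixed $i$ this probability is at least
\[
\E(1-f_i(T))(1-g_i(T'))-\frac{I(B_i;A^N|B_{T\setminus i})+I(A_i;B^N|A_{T'\setminus i})+4}{\theta}.
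\]
The chain rule gives $\int_0^{1/2}\sum_iI(B_i;A^N|B_{T\setminus i})\,dt\le I(A^N;B^N)\le aN$, and likewise with $A$ and $B$ exchanged. Therefore
\begin{align*}
\frac{I(A^N;B^N)}{aN}&\ge1-2\Psi_A(\tfrac12)-2\Psi_B(\tfrac12)+2\int_0^{1/2}\omega(t)\,dt-O(\e)\\
&=\frac12+\frac{\Gamma_A(\frac12)+\Gamma_B(\frac12)}2+2\int_0^{1/2}\omega(t)\,dt-O(\e).
\end{align*}
Together with~\eqref{eq:Gamma}, this proves (a).

Assume from now on the hypothesis of (b). Then $\Gamma(\frac12)$ and $\int_0^{1/2}\omega$ are $O(\e)$. By~\eqref{eq:Gamma}, $\Psi(t)=t^2/2+O(\e)$ on $[0,\frac12]$. Approximate monotonicity lets us compare $\psi(t)$ with its averages over adjacent intervals of length $\sqrt\e$, and $\omega(t)$ with its average over $[\frac14,\frac12]$. Using~\eqref{eq:G} as well, we obtain for $t\le\frac14$
\begin{equation}\label{eq:profile}
\psi(t)=t+O(\sqrt\e),\qquad G(t)=2t-t^2+O(\sqrt\e),\qquad\omega(t)=O(\e).
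\end{equation}
In particular $\psi$ is not constant, so $N\ge2$.

Set $p=\e^{1/14}\le\frac18$, and from now on let $(T,T')$ be a disjoint pair of density $p$. For $J=D(T)\cap D(T')$,
\[
H(J,Q_J)\le I(B_T;B_{T'})+H(J,Q_J|B_T)+H(J,Q_J|B_{T'}).
\]
By~\eqref{eq:J} and~\eqref{eq:profile},
\[
\E|J|/N\le2G_B(p)-G_B(2p)+O(\e)=2p^2+O(\sqrt\e).
\]
On the other hand, $\E|J|/N=2p\psi_B(p)+(1-2p)\E f_i(T)f_i(T')$. Hence
\begin{equation}\label{eq:disj}
\E f_i(T)=p+O(p^7),\qquad\E f_i(T)f_i(T')=O(p^7).
\end{equation}

\subsection{Finding a partner for each index}
This step follows the spectral method for intersecting families~\cite{Fr}. It includes a direct proof of the form of the Friedgut--Kalai--Naor theorem~\cite{FKN} that we need.

Fix $i$ and the values of $(Z,B^N,\Theta)$. Then $f=f_i$ is a Boolean function of the bits $x_j=1\{j\in T\}$, $j\ne i$. Write $\E_x$ for expectation over the index sets only. Let $\mu=\E_xf$, and let $w_l$ be the squared norm of the degree-$l$ part of $f$ in the $p$-biased Fourier expansion. The indicators of $j\in T$ and $j\in T'$ have correlation $-\gamma$, where $\gamma=p/(1-p)$. For $l\ge2$ we have $(-\gamma)^l+\gamma\ge\gamma-\gamma^3\ge p$. Since $\sum_{l\ge1}w_l=\mu-\mu^2$,
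\[
\E_xf(T)f(T')=\sum_l(-\gamma)^lw_l\ge\frac{(\mu-p)^2+p(\mu-p)}{1-p}+p\sum_{l\ge2}w_l .
\]
The degree-one part of $f$ is $L=\sum_jc_j(x_j-p)$, where
\[
c_j=\E_x[f|x_j=1]-\E_x[f|x_j=0]\in[-1,1].
\]
Put $y=f-p$ and $\kappa^2=\E_x(y-L)^2=(\mu-p)^2+\sum_{l\ge2}w_l$. Averaging the preceding inequality and using~\eqref{eq:disj}, we find $\E\kappa^2=O(p^6)$.

We compare the moments of $y$ and $L$. Since $y^2=(1-2p)y+p(1-p)$ and $|\E_xy|\le\kappa$,
\[
\E_xy^2=p(1-p)+O(\kappa),\qquad\E_xy^3=p(1-p)(1-2p)+O(\kappa).
\]
By independence,
\[
\E_xL^2=p(1-p)\sum_jc_j^2,\qquad\E_xL^3=p(1-p)(1-2p)\sum_jc_j^3 .
\]
Moreover, $\E_xL^2\le\frac14$ and $\E_xL^4\le3(\E_xL^2)^2+\E_xL^2\le1$. By the Cauchy--Schwarz inequality, the second and third moments of $L$ differ from those of $y$ by $O(\kappa)$. Thus both $\sum c_j^2$ and $\sum c_j^3$ equal $1+O(\kappa/p)$. As $\sum c_j^3\le(\max_jc_j)\sum c_j^2$, we conclude that $\max_jc_j\ge1-O(\kappa/p)$.

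Let $\pi_B(i)\ne i$ be the first index attaining this maximum. The map $\pi_B$ is a function of $(Z,B^N,\Theta)$. Since $\E_x[f|x_j=1]\ge c_j$ and $\E\kappa=O(p^3)$,
\begin{equation}\label{eq:dict}
\P\{f_i(T\cup\{\pi_B(i)\})=0\}=O(p^2).
\end{equation}
Define $\pi_A$ from $(Z,A^N,\Theta)$ in the same way. When $\pi_A(i)\ne\pi_B(i)$, the event $\{\pi_B(i)\in T,\ \pi_A(i)\in T'\}$ has probability $p^2$. By~\eqref{eq:dict} and its analogue for $A$,
\[
\omega(p)\ge p^2\P\{\pi_A(i)\ne\pi_B(i)\}-O(p^3).
\]
So~\eqref{eq:profile} gives $\P\{\pi_A(i)\ne\pi_B(i)\}=O(p)$.

Conditioning on $\pi_B$ itself might reveal too much about $B^N$. Instead, use fresh randomness to draw a map $\sigma$ from the conditional distribution of $\pi_A$ given $(Z,B^N,\Theta)$. Then $\sigma$ has no fixed point, $\P\{\sigma(i)\ne\pi_B(i)\}=O(p)$, and
\[
I(\sigma;B^N)=I(\pi_A;B^N)\le I(A^N;B^N)\le aN.
\]
Let $\Omega=(\sigma,T,B_T)$. Given $Z$, we have the Markov chain $\Omega\to B^N\to A^N$. By~\eqref{eq:dict}, with probability $1-O(p)$ the word $B_i$ lies in a list of size at most $2^{2\theta}$ determined by $(Z,\Omega,B_{\sigma(i)})$. Also $I(\Omega;B^N)\le aN+pmN$. Therefore
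\begin{equation}\label{eq:Omega}
\sum_iH(B_i|B_{\sigma(i)},\Omega)=O(pbN),\qquad H(B^N|\Omega)\ge(1-O(p))bN .
\end{equation}

\subsection{The partners form a matching of equal strings}
Condition on $\Omega$. Consider the components $O_1,O_2,\dots$ of the graph with edges $\{i,\sigma(i)\}$, ordered by their least elements. Each has at least two elements and contains exactly one cycle of $\sigma$. Let $B_{<s}$ denote the $B$-words in the components before $O_s$. For a word with index in $O_s$, \emph{light} now refers to its distribution given $(Z,\Omega,B_{<s})$ and the threshold $\theta$.

Choose a root $j_s$ on the cycle of each $O_s$, by any rule depending on $\sigma$. Iterating $\sigma$ from any element of $O_s$ reaches $j_s$. So, for each value of $\Omega$,
\[
H(B_{O_s}|B_{<s})\le H(B_{j_s}|B_{<s})+\sum_{i\in O_s}H(B_i|B_{\sigma(i)}).
\]
Sum over $s$, average over $\Omega$, and use~\eqref{K3} and~\eqref{eq:Omega}. Since $m\le(2+\e)b$, the expected number of components with $B_{j_s}$ light is at least $(\frac12-O(p))N$.

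There are at most $N/2$ components, and the number of size at least three is at most $N$ minus twice the number of components. Hence, on average, $(\frac12-O(p))N$ components have size two, and only $O(pN)$ components have a root word that is not light. Using each of the two choices of root shows that, on average, only $O(pN)$ components of size two contain a $B$-word that is not light.

For the $A$-words, let $s(i)$ index the component of $i$. The Markov chain gives
\[
\sum_iH(P_i|\Omega,B_{<s(i)})\ge H(P^N|B^N)\ge(1-\e)bN-aN.
\]
By~\eqref{K3}, the expected number of $A$-words that are not light is $O(\e N)$.

Let the matching consist of the components of size two. It is generated from $(B^N,Z)$ and independent randomness. Let $N_{\ne}$ be the number of its pairs $\{i,j\}$ with $\alpha_i\ne\alpha_j$. Apply~\eqref{eq:F} to each pair $O_s$, conditionally on $(Z,\Omega,B_{<s})$. The Markov chain and the chain rule give
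\[
\Big(\frac12+\e\Big)aN\ge I(A^N;B^N)\ge I(A^N;B^N|\Omega)\ge a\Big(\frac N2+\E N_{\ne}-O(pN)\Big)-\frac{3N}2 .
\]
Thus $\E N_{\ne}=O(pN)$. Since $p=\e^{1/14}$, this proves (b).\done

\end{document}
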